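\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathscr A}
\newcommand{\RR}{\mathscr R}
\newcommand{\Pj}{\mathscr P}
\newcommand{\CC}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\title{Provable Stable Fourier Phase Retrieval in Two and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reconstruction of an image from one noisy, oversampled pattern of Fourier intensities. Take an arbitrary image of side $N$ and perturb its four corner pixels by random amounts of size $\sigma$. We prove that, with high probability, Riemannian gradient descent with a spectral initialization recovers the perturbed image, up to the trivial ambiguities, in time polynomial in $N/\sigma$. It tolerates adversarial noise of inverse polynomial size, and its error is optimal to first order in the noise. The result extends to unknown non-collinear supports, to a single random phase mask, and to every higher dimension. To our knowledge, earlier guarantees of this kind needed several patterns, a known reference, or a special image. The analysis derives a restricted isometry on one tangent space of the rank-one manifold, and the spectral gaps of the initialization, from the geometry of the complex zeros of the image's transform.
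\end{abstract}

\section{Introduction}
Fourier phase retrieval is the reconstruction problem of coherent diffraction imaging, speckle imaging and wavefront sensing \cite{Fienup,BBE}. Let $x=(x_k)$ be an unknown real or complex image supported in $\{0,\ldots,N\}^2$, where $N\ge2$, and put $n=(N+1)^2$. One wants to find $x$ from the fewer than $4n$ intensities
\begin{equation}\label{eq:mea}
\Big|\sum_k x_ke^{ik\cdot\omega}\Big|^2+\text{noise},\qquad \omega\in\tfrac{2\pi}{2N+1}\{0,\ldots,2N\}^2 .
\end{equation}
The noise is real and otherwise arbitrary, with root mean square at most $\eta$. The intensities do not change under a global phase, a translation, or passage to the \emph{twin} $\tilde x_k=\overline{x_{-k}}$. We call the images obtained by these operations the \emph{associates} of $x$.

In one dimension there are typically exponentially many other solutions. In two or more dimensions almost every polynomial is irreducible, so almost every image is determined up to associates \cite{BS,Hayes}. It has remained open whether typical images can be recovered both efficiently and stably; see the survey \cite{BBE}. Stability is a real obstacle, since the problem can be extremely ill-conditioned even when its solution is unique \cite{BEGM}. Existing approaches fall into three groups.
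\begin{itemize}
\item Projection methods, such as the hybrid input-output algorithm \cite{Fienup}, are standard in practice. No global recovery guarantee is known for them in the model \eqref{eq:mea}.
\item Algebraic methods factor the autocorrelation polynomial. With exact data this takes polynomial time, for example by Gao's algorithm \cite{Gao}, which is based on a differential equation of Ruppert \cite{Ruppert}. Numerical versions track complex zeros \cite{IL,LFB}, or compute singular vectors of Ruppert's matrix and refine the result by Gauss--Newton steps \cite{KMYZ}. These works give no polynomial bound on the amplification of noise.
\item Provably stable methods change the problem. They add a known reference \cite{Holo}, restrict to special objects such as those with a dominant pixel \cite{Brabec}, or record many randomly masked patterns. The number of masks was $O(\log^4n)$ in \cite{CLS} and has recently been reduced to $O(\log n)$ \cite{HL}.
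\end{itemize}

\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
\hline\hline
 & Patterns & Image & Polynomial Time & Polynomial Stability\\
\hline
this paper & one & arbitrary, corners perturbed & yes & yes\\
\cite{Hayes,Fannjiang} & one & generic or randomly masked & uniqueness only & not shown\\
\cite{Gao,KMYZ} & one & irreducible & yes & not shown\\
\cite{Holo,Brabec} & one & reference or special class & yes & yes\\
\hline
\end{tabular}
\caption{Guarantees for phase retrieval from a single oversampled pattern.}\label{tab}
\end{table}

We settle the question in the sense of smoothed analysis \cite{ST}; see Table~\ref{tab}. Only the pixels at the vertices of the convex hull of the support have to be random. All other pixels may be chosen by an adversary. The method has two parts.
\begin{itemize}
\item The iteration is \emph{Riemannian gradient descent} on rank-one matrices. We follow the scheme that Cai, Miao, Wang and Xian \cite{CMWX} use for tensors, whose matrix version is in \cite{WCCL}. After a spectral start, an isometry contracts the tangential part of the error, while the normal part is quadratically small. A restricted isometry on all low-rank matrices is impossible here, because an image and its twin have equal data. The contraction, however, needs it only on the tangent space at the solution, and there we prove it.
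\item The start is obtained from \emph{Ruppert's equation}, as in \cite{Gao,KMYZ}. What is new is the quantitative analysis. We show that the complex zero curve of the image is connected by a chain of polynomially many well-conditioned discs, and that a polynomial which is small on this curve is nearly divisible by the image. This gives all the spectral gaps, including the tangent space isometry.
\end{itemize}
The exponents in our bounds are absolute constants. They are large, and we have not computed them.

Section~\ref{sec:pre} fixes notation and Section~\ref{sec:alg} describes the algorithms. The guarantees are stated in Section~\ref{sec:main} and proved in Section~\ref{sec:proofs}.

\section{Notations and Preliminaries}\label{sec:pre}
The letter $C$ denotes positive absolute constants, which may change between occurrences.

\subsection{Images as Laurent Polynomials}
We identify a finitely supported array $h$ with the function $h(\zeta)=\sum_kh_ke^{k\cdot\zeta}$ on $\mathbb X=\C^2/2\pi i\Z^2$. This is a Laurent polynomial in $e^{\zeta_1},e^{\zeta_2}$. Products are products of functions, and $\nabla=(\partial_1,\partial_2)$ is the holomorphic gradient. The twin is $\tilde h(\zeta)=\overline{h(-\bar\zeta)}$. We write $\bm h$ for the coefficient vector and $\|h\|$ for its Euclidean norm. An inverse discrete Fourier transform turns \eqref{eq:mea} into
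\[
y=f+e,\qquad f=x\tilde x,\qquad \tilde e=e,\qquad \|e\|\le\eta .
\]

For a convex lattice polygon $K$, possibly a point, let $\PP_K$ be the space of arrays supported in $K$, and put
\[
m_K(\zeta)=\max_{k\in K}|e^{k\cdot\zeta}|,\qquad\text{so that}\qquad m_{K+K'}=m_Km_{K'}.
\]
If $K\subset[-3N,3N]^2$, $h\in\PP_K$ and $|\zeta'-\zeta|\le1/N$, then termwise estimation gives
\begin{equation}\label{eq:basic}
m_K(\zeta')\le Cm_K(\zeta),\qquad |h(\zeta')|+|\nabla h(\zeta')|+\|\nabla^2h(\zeta')\|\le CN^3\|h\|\,m_K(\zeta).
\end{equation}

Let $P$ be the convex hull of the support of $x$, and let $Q=P-P$. Each vertex of $Q$ has a unique representation $v-v'$ with $v,v'\in P$. Both are vertices of $P$, and every vertex of $P$ occurs as some $v$. Hence, at a vertex of $Q$,
\begin{equation}\label{eq:vertex}
f_{v-v'}=x_v\overline{x_{v'}},\qquad(\tilde x\nabla x)_{v-v'}=v\,f_{v-v'},\qquad(x\nabla\tilde x)_{v-v'}=-v'f_{v-v'}.
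\end{equation}
The zero curves of $x$ and $\tilde x$ in $\mathbb X$ are $\CC$ and $\tilde\CC$. Their parts with $|\re\zeta|\le R$ are $\CC_R$ and $\tilde\CC_R$.

\subsection{The Rank-One Manifold}
For a Hermitian matrix $Z$ indexed by the lattice points of $P$, put $(\A Z)_k=\sum_{i-j=k}Z_{ij}$. Then $\A(\bm z\bm z^*)=z\tilde z$ and $\|\A\|^2\le n$. The tangent space of the manifold of positive semidefinite rank-one matrices at $Z=\bm z\bm z^*$ is
\[
\mathbb S_Z=\{\bm z\bm h^*+\bm h\bm z^*:\ \bm z^*\bm h\in\R\}.
\]
The projection onto it is $\Pj_ZG=\Pi_ZG+G\Pi_Z-\Pi_ZG\Pi_Z$, where $\Pi_Z=Z/\|z\|^2$. Let $\mathscr H_1$ be a best approximation, in Frobenius norm, by a positive semidefinite matrix of rank at most one. With $X=\bm x\bm x^*$, the lower isometry constant on the tangent space is
\[
\mu=\min\{\|\A W\|:\ W\in\mathbb S_X,\ \|W\|_F=1\}.
\]
It is the same for all associates of $x$.

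\subsection{Two Facts from Algebraic Geometry}
For $\xi\in\R^2$, the initial form $h^\xi$ is the sum of the terms of $h$ that maximize $k\cdot\xi$. Thus $h^0=h$.

\begin{fact}[Bernstein \cite{Bernstein}]\label{f:bern}
If the Newton polygons of two Laurent polynomials $h_1,h_2$ have positive mixed area, then for some $\xi\in\R^2$, possibly zero, $h_1^\xi$ and $h_2^\xi$ have a common zero in $\mathbb X$.
\end{fact}

\begin{fact}[Yomdin \cite{Yomdin}, in the form of Donaldson \cite{Donaldson}]\label{f:yom}
Let $F$ be a real polynomial of degree at most $D$, with $D\ge2$, in at most four variables. Then $\{|u|\le1,\ F(u)\le1\}$ is a union of at most $D^C$ pieces, and any two points of one piece are joined in $\{|u|\le1,\ F(u)\le2\}$ by a path of length at most $D^C$.
\end{fact}

\section{Algorithms}\label{sec:alg}
\subsection{Spectral Initialization}
For $g=(g_1,g_2)\in\PP_Q^2$, Ruppert's operator is
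\[
\RR_fg=f(\partial_1g_2-\partial_2g_1)-g_2\partial_1f+g_1\partial_2f=f^2\big(\partial_1(g_2/f)-\partial_2(g_1/f)\big).
\]
It is linear in $f$ and in $g$. Logarithmic gradients have no curl, so its kernel contains
\begin{equation}\label{eq:kernel}
\mathbb K=\{c_+\tilde x\nabla x+c_-x\nabla\tilde x+fb:\ c_\pm\in\C,\ b\in\C^2\}.
\end{equation}
The subspace $\mathbb K_f=\{c\nabla f+fb:\ c\in\C,\ b\in\C^2\}$ is known from the data. Algorithm 1 finds the remaining direction, extracts $g=\tilde x\nabla x$ from it, and solves the linear equation $f\nabla z=gz$. We write $\mathscr Q_y$ for the orthogonal projection onto $\mathbb K_y$.

\paragraph{Algorithm 1 (spectral initialization).} The input is $y$ and a parameter $\kappa$.
\begin{enumerate}
\item Let $Q$ be the convex hull of $\{k:|y_k|\ge\kappa^{-4}/2\}$. Set $y_k=0$ outside $Q$.
\item Let $w\in\PP_Q^2$ be a unit eigenvector for the smallest eigenvalue of $\RR_y^*\RR_y+\mathscr Q_y$.
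\item Minimize $\sum_{i=1}^2\|w_i^2-\alpha w_i\partial_iy+\beta(\partial_iy)^2-yu_i\|^2$ over $\alpha,\beta\in\C$ and $u_1,u_2\in\PP_Q$. Let $c_\pm$ be the roots of $c^2-\alpha c+\beta$, in either order. Put $g=(w-c_-\nabla y)/(c_+-c_-)$.
\item Fix a vertex $k^0$ of $Q$ and replace $g$ by $g-y\,g_{k^0}/y_{k^0}$. For each vertex $k$ of $Q$, round $g_k/y_k$ to the nearest point of $\Z^2$. Let $P_0$ be the convex hull of these points.
\item Let $z\in\PP_{P_0}$ minimize $\|y\nabla z-gz\|$ subject to $\|z\|=1$. Return $P_0$ and $Z_0=y_0\,\bm z\bm z^*$.
\end{enumerate}
The main work is two eigenvector problems and one least squares problem, each of dimension $O(n)$.

\subsection{Riemannian Gradient Descent}
\paragraph{Algorithm 2.} On matrices indexed by the lattice points of $P_0$, iterate
\[
Z_{l+1}=\mathscr H_1\big(Z_l-n^{-1}\Pj_{Z_l}\A^*(\A Z_l-y)\big),\qquad l=0,1,\ldots
\]
The projected gradient needs only a few convolutions. The argument of $\mathscr H_1$ has rank at most two, so the retraction is a $2\times2$ eigenproblem. One iteration costs $O(n\log n)$ operations.

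\section{Recovery Guarantee}\label{sec:main}
\subsection{Regular Images}
Let $B$ be the absolute constant chosen in Section~\ref{sec:prob}. Let $\kappa_0$ be a sufficiently large absolute constant, chosen after $B$.

\begin{defn}
Let $\kappa\ge\kappa_0N$. An image $x$ is \emph{$\kappa$-regular} if $\|x\|\le1$, $P$ has nonempty interior, and:
\begin{itemize}
\item[(R1)] $|x(\zeta)|+|\nabla x(\zeta)|\ge m_P(\zeta)/\kappa$ for all $\zeta\in\mathbb X$;
\item[(R2)] within distance $\kappa^{-5}$ of each point of $\CC_{3\kappa^2}$ there is $\zeta'\in\CC$ with $|\tilde x(\zeta')|\ge\kappa^{-B}m_{-P}(\zeta')$.
\end{itemize}
\end{defn}
Condition (R1) says that $\CC$ is quantitatively smooth. Condition (R2) says that it does not nearly share a disc with $\tilde\CC$. The two curves may still cross or touch.

\subsection{Main Results}
\begin{theorem}[Stable recovery]\label{thm:det}
There are absolute constants $C_1,C_2$ such that every $\kappa$-regular image $x$ has the following properties.
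\begin{itemize}
\item[(a)] We have $\mu\ge\kappa^{-C_1}$. For every $z\in\PP_P$ there is an associate $x'$ of $x$ with
\[
\|\bm z\bm z^*-\bm x'\bm x'^*\|_F\le\kappa^{C_1}\|z\tilde z-x\tilde x\|.
\]
\item[(b)] Suppose that $\eta\le\kappa^{-C_2}$, and that the rank-one matrix $Z_0$ of Algorithm 1 is computed to within $\kappa^{-C_2}$ in Frobenius norm. Then there is an associate $x'$ of $x$ such that the iterates of Algorithm 2 satisfy
\[
\|Z_l-\bm x'\bm x'^*\|_F\le\Big(1-\frac{\mu^2}{2n}\Big)^l+\frac{\eta}{\mu}+\kappa^{C_1}\eta^2\qquad\text{for all }l\ge0.
\]
\end{itemize}
\end{theorem}

The coefficient $1/\mu$ cannot be improved by any estimator. Let $W=\bm x\bm h^*+\bm h\bm x^*$ attain $\mu$. Both images $x\pm th$ are consistent with $y=f$ at noise level $t\mu+O(t^2)$, and their lifts are $2t$ apart. For small $t$, other associates are no closer, because (R2) prevents $\tilde x$ from being a multiple of a translate of $x$.

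\begin{theorem}[Regularity is typical]\label{thm:prob}
Let $P\subset[0,N]^2$ be a convex lattice polygon with nonempty interior, and let $x\in\PP_P$ be random. Suppose that for every vertex $v$ of $P$,
\begin{equation}\label{eq:spread}
\Pr\big(|x_v-a|\le t\ \big|\ (x_k)_{k\ne v}\big)\le t/\sigma\qquad\text{for all }a\in\C,\ t>0.
\end{equation}
Then, for every $\kappa\ge\kappa_0N$,
\[
\Pr\big(\|x\|\le1\text{ and $x$ is not $\kappa$-regular}\big)\le\frac{N^C}{\sigma\sqrt\kappa}.
\]
\end{theorem}

Condition \eqref{eq:spread} also covers independent real or complex Gaussian perturbations of all pixels.

\begin{corollary}[Smoothed polynomial time]\label{cor:main}
Let $\sigma,\delta\in(0,1/4]$. Let $x^0$ be any image supported in $\{0,\ldots,N\}^2$ with $\|x^0\|\le1/2$. Form $x$ in one of two ways.
\begin{itemize}
\item[(i)] Add independent uniform variables on $[0,\sigma]$ to the four corner pixels of $x^0$.
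\item[(ii)] Multiply the pixels of $x^0$ by independent uniform phases. Here we assume that the support is not collinear and that $|x_v^0|\ge\sigma$ at the vertices of its convex hull.
\end{itemize}
There is $T=(N/(\sigma\delta))^{C}$ such that the following holds with probability at least $1-\delta$. For every noise with $\eta\le1/T$ and every $\varepsilon\in(0,1/2)$, Algorithms 1 and 2 find an associate of $x$ to within $T\eta+\varepsilon$, in $T\log(1/\varepsilon)$ arithmetic operations. They are not given the support.

The same conclusion holds in every dimension $d\ge2$, with $(2N+1)^d$ in place of $N$, for every random $x$ on $\{0,\ldots,N\}^d$ with $\|x\|\le1$ whose support has a fixed convex hull of dimension at least two and which satisfies \eqref{eq:spread} at its vertices.
\end{corollary}
\begin{proof}
Both models satisfy \eqref{eq:spread} with $\sigma/2$ in place of $\sigma$. Apply the two theorems with $\kappa=(N/(\sigma\delta))^C$. Section~\ref{sec:det} shows that the linear algebra problems in Algorithm 1 have gaps at least $\kappa^{-C}$, so the required accuracy is reached in polynomial time. Passing from $Z_l$ to its factor costs a factor $C/\|x\|\le C\kappa^2$, by Lemma~\ref{lem:chart}(c).

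In dimension $d$, let $\pi_i(k)=\big(\sum_j(2N+1)^{j-1}k_j,\ k_i\big)$ for $1\le i\le d$. Each $\pi_i$ is linear and injective on $\{-N,\ldots,N\}^d$. Relabelling by $\pi_i$ therefore preserves norms and commutes with autocorrelation. Vertices of $\pi_i(P)$ are images of vertices of $P$, so \eqref{eq:spread} is inherited. The first component of $\pi_i$ is not constant on $P$, and $\dim P\ge2$, so $\pi_i(P)$ has interior for some $i$. By a union bound, the relabelled image is regular for all such $i$, and Step 1 recognizes these $i$. The recovered associate has a support point at the origin. Its support thus lies in $\pi_i(\{-N,\ldots,N\}^d)$, where the relabelling can be undone.
\end{proof}

In model (ii) the recovered object is the masked image. This case is an algorithmic and stable counterpart of Fannjiang's irreducibility theorem for random illumination \cite{Fannjiang}.

\section{Proofs}\label{sec:proofs}
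In this section $a\lesssim b$ means $a\le\kappa^Cb$, and $O_\kappa(b)$ is a quantity of norm $\lesssim b$. We take $\kappa_0$ so large that $\kappa^Ce^{-\kappa}\le1/2$ for each of the finitely many exponents that occur. Thus
\begin{equation}\label{eq:absorb}
1\lesssim\epsilon+e^{-\kappa}\quad\Longrightarrow\quad\epsilon\gtrsim1.
\end{equation}
We use \eqref{eq:basic} without comment. In Sections~\ref{sec:lem} and \ref{sec:det}, $x$ is $\kappa$-regular. The reflection $\zeta\mapsto-\bar\zeta$ shows that (R1) and (R2) also hold with $x,P$ and $\tilde x,-P$ exchanged. So do the lemmas.

\subsection{Key Lemmas}\label{sec:lem}
We begin with the local shape of $\CC$. Put $\rho=\kappa^{-4}$. The first two lemmas do not use (R2).

\begin{lemma}\label{lem:chart}
\begin{itemize}
\item[(a)] Let $m=m_P(\zeta^0)$ and suppose $|x(\zeta^0)|\le\kappa^{-6}m$. There are unitary affine coordinates $(t,s)$ centred at $\zeta^0$ with the following properties. In the \emph{chart} $|t|,|s|\le\rho$, the curve $\CC$ is the graph of a holomorphic function $s=\psi(t)$ on $|t|\le\rho$, and
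\[
|\psi'|\le\tfrac1{100},\qquad|\partial_sx|\ge\frac{m}{2\kappa},\qquad|x(t,s)|\ge\frac{m}{2\kappa}|s-\psi(t)|.
\]
\item[(b)] On each slab $\Sigma=\{|\re\zeta-\xi|\le1\}$ we have $\operatorname{area}(\CC\cap\Sigma)\lesssim1$ and $\int_\Sigma m_P/|x|\,dV\lesssim1$.
\item[(c)] We have $\|xu\|\gtrsim\|u\|$ for all $u$ supported in $[-2N,2N]^2$, and $|x_v|\ge\kappa^{-2}$ at all vertices $v$ of $P$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Choose the coordinates so that $\nabla x(\zeta^0)=(0,a)$. By (R1), $|a|\ge0.9m/\kappa$. In the chart,
\[
|\nabla x-(0,a)|\le CN^3\rho m\le|a|/1000 .
\]
Hence $|x-as|<|as|$ when $|s|=\rho$. By Rouch\'e's theorem, $x(t,\cdot)$ has exactly one zero $\psi(t)$. The three bounds follow from the displayed estimate.

(b) Cover $\Sigma$ by $\lesssim1$ balls of diameter $\rho$. Each ball either satisfies $|x|>\kappa^{-6}m_P$ throughout or lies in a chart. In a chart, use (a) and the integrability of $1/|s|$ in the plane.

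(c) The coefficient $u_k$ is the mean of $ue^{-k\cdot\zeta}$ over $|\re\zeta|\le1/N$. There $|u|\lesssim\|xu\|/|x|$, so (b) gives the first claim. Letting $\re\zeta\to\infty$ along a ray inside the normal cone at $v$ turns (R1) into $|x_v|(1+|v|)\ge1/\kappa$.
\end{proof}

The next lemma is where two dimensions are essential.

\begin{lemma}\label{lem:conn}
The set $\CC_{3\kappa^2}$ is nonempty and connected.
\end{lemma}
\begin{proof}
Suppose $x=h_1h_2$, where neither factor is a monomial. Their Newton polygons satisfy $P_1+P_2=P$. Neither is a point and they are not parallel segments, so their mixed area is positive. By Fact~\ref{f:bern}, some initial forms $h_1^\xi,h_2^\xi$ have a common zero $\zeta$. Along $\zeta+t\xi$ with $t\to+\infty$, both $h_i/m_{P_i}$ tend to zero and both $\nabla h_i/m_{P_i}$ stay bounded. This contradicts (R1). So $x$ is irreducible, and $\CC$ is nonempty and connected. It is smooth by (R1).

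The function $\phi=|\re\zeta|^2$ is proper on $\CC$. At a critical point with $\xi=\re\zeta\ne0$, the vector $\nabla x$ is a complex multiple of $\xi$. Let $v\in P$ maximize $v\cdot\xi$, and put $t_k=(v-k)\cdot\xi\ge0$. Since $x(\zeta)=0$,
\[
|\xi|\,|\nabla x|=|\xi\cdot\nabla x|=\Big|\sum_kt_kx_ke^{k\cdot\zeta}\Big|\le m_P\sum_k|x_k|\,t_ke^{-t_k}\le(N+1)m_P.
\]
By (R1), $|\xi|\le(N+1)\kappa<\kappa^2$. Therefore the gradient flow of $-\phi$ retracts $\CC$ onto $\CC_{3\kappa^2}$.
\end{proof}

To get around the zeros of $\tilde x$ on $\CC$ we use the classical minimum modulus argument.

\begin{lemma}\label{lem:loop}
In the chart at any $\zeta^0\in\CC_{3\kappa^2}$ there is $\varrho\in[\rho/8,\rho/4]$ such that $|\tilde x|\gtrsim m_{-P}$ on the loop $\Gamma=\{(t,\psi(t)):|t|=\varrho\}$. Consequently, if $h\in\PP_P$ and $|h\tilde x|\le\epsilon m_Q$ on $\CC_{3\kappa^2}$, then $|h|\lesssim\epsilon m_P$ on $\CC_{2\kappa^2}$.
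\end{lemma}
\begin{proof}
Let $F(t)=\tilde x(\rho t,\psi(\rho t))/(\kappa^3m_{-P}(\zeta^0))$. Then $|F|\le1$ on the unit disc. By (R2), $|F(t_0)|\ge\gamma:=\kappa^{-B-4}$ for some $|t_0|\le1/\kappa$. Write $F=F_1F_2$, where $F_1$ is the Blaschke product over the zeros $a_1,\ldots,a_J$ in $|t|\le1/2$. Then $|F_2|\le1$, and each Blaschke factor has modulus at most $2/3$ at $t_0$. Hence $J\le C\log(1/\gamma)$ and $|F_2(t_0)|\ge\gamma$.

Harnack's inequality for $-\log|F_2|$ gives $|F_2|\ge\gamma^C$ on $|t|\le1/4$. On $|t|=r$ we have $\log|F_1|\ge\sum_j\log\big(\big|r-|a_j|\big|/2\big)$. The average of this sum over $r\in[1/8,1/4]$ is at least $-CJ$. So $|F|\ge\gamma^C$ on one of these circles. The last claim follows from the maximum principle on the disc bounded by $\Gamma$.
\end{proof}

We now show that a polynomial which is small on $\CC$ is nearly divisible by $x$.

\begin{lemma}\label{lem:div}
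Let $K=\{0\}$ or $K=-P$. If $h\in\PP_{P+K}$ and $|h|\le\epsilon m_{P+K}$ on $\CC_{2\kappa^2}$, then there is $q\in\PP_K$ with
\[
\|q\|\lesssim\|h\|,\qquad\|h-xq\|\lesssim\epsilon+e^{-\kappa}\|h\|.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be smooth on $\R^2$ and supported in $|\xi|\le1/N$, with $0\le\chi\lesssim1$ and $\int\chi=(2\pi)^{-2}$. For lattice points $k\in[-2N,2N]^2$, put
\[
U_k(\xi)=\int_{\mathbb X}\frac{h(\zeta)}{x(\zeta)}\,e^{-k\cdot\zeta}\chi(\re\zeta-\xi)\,dV(\zeta).
\]
By Lemma~\ref{lem:chart}(b) the integral converges, and
\begin{equation}\label{eq:U}
|U_k(\xi)|\lesssim\|h\|\,m_K(\xi)e^{-k\cdot\xi}.
\end{equation}
Summing under the integral gives
\begin{equation}\label{eq:conv}
\sum_{j\in P}x_jU_{k-j}(0)=h_k\qquad(k\in P+K).
\end{equation}

Pull back the identity $\partial_{\bar u}(1/u)=\pi\delta_0$ by $x$, which is a submersion near $\CC$. By the coarea formula,
\[
\partial_{\bar\zeta_i}(1/x)=\pi\,\overline{\partial_ix}\,|\nabla x|^{-2}\,dA
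\]
as distributions, where $dA$ is area measure on $\CC$. Also $\partial_{\xi_i}\chi(\re\zeta-\xi)=-2\partial_{\bar\zeta_i}\chi(\re\zeta-\xi)$. Integration by parts, (R1) and Lemma~\ref{lem:chart}(b) now give, for $|\xi|\le\kappa^2$,
\begin{equation}\label{eq:dU}
|\nabla U_k(\xi)|\le C\int_\CC\frac{|h|}{|\nabla x|}|e^{-k\cdot\zeta}|\,\chi(\re\zeta-\xi)\,dA\lesssim\epsilon\,m_K(\xi)e^{-k\cdot\xi}.
\end{equation}

Suppose $k\notin K$. There is a unit vector $\nu$ with $\nu\cdot k\ge\max_{k'\in K}\nu\cdot k'+1/(2N)$. This is clear for $K=\{0\}$. For $K=-P$ it holds because every edge has an integer normal of length at most $2N$. Thus $m_K(t\nu)e^{-tk\cdot\nu}\le e^{-t/(2N)}$ for $t\ge0$. Integrate \eqref{eq:dU} along $t\nu$ for $0\le t\le\kappa^2$, and use \eqref{eq:U} at the endpoint. This gives $|U_k(0)|\lesssim\epsilon+e^{-\kappa}\|h\|$. By \eqref{eq:U} and \eqref{eq:conv}, the array $q=(U_k(0))_{k\in K}$ has the required properties.
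\end{proof}

For an exact solution of Ruppert's equation, the residue of $g/f$ is constant along $\CC$. Here is a stable version.

\begin{lemma}\label{lem:res}
Let $g\in\PP_Q^2$, $\|g\|=1$ and $\epsilon=\|\RR_fg\|$. There is $c\in\C$ with $|c|\lesssim1$ such that $|g-c\nabla f|\lesssim\epsilon m_Q$ on $\CC_{3\kappa^2}$.
\end{lemma}
\begin{proof}
Fix $\zeta^0\in\CC_{3\kappa^2}$, its chart and its loop $\Gamma$, and put $M=m_Q(\zeta^0)$. Write $g_1d\zeta_1+g_2d\zeta_2=g_tdt+g_sds$. The unitary change of coordinates multiplies $\RR_fg$ by a constant of modulus one. Hence
\[
E:=f^2\big(\partial_t(g_s/f)-\partial_s(g_t/f)\big)
\]
satisfies $|E|\lesssim\epsilon M^2$ in the chart.

On $\Gamma$ we have $|\partial_sf|=|\tilde x\,\partial_sx|\gtrsim M$. By Taylor's formula there is a radius $r\gtrsim1$ such that, for $|t|=\varrho$, the only zero of $f(t,\cdot)$ in $|s-\psi(t)|\le r$ is $\psi(t)$, and $|f|\gtrsim M$ on the boundary circle. Define
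\[
c(t)=\frac{g_s}{\partial_sf}(t,\psi(t))=\frac1{2\pi i}\oint\frac{g_s}{f}\,ds .
\]
Then $|c(t)|\lesssim1$. The contour can be kept fixed locally in $t$, and $\partial_s(g_t/f)$ integrates to zero. So
\[
|c'(t)|=\Big|\frac1{2\pi i}\oint\frac{E}{f^2}\,ds\Big|\lesssim\epsilon .
\]
Moreover $E=g_t\partial_sf-g_s\partial_tf$ on $\Gamma$, so $|g_t-c(t)\partial_tf|=|E/\partial_sf|\lesssim\epsilon M$ there. With $c_{\zeta^0}=c(\varrho)$ we obtain
\begin{equation}\label{eq:local}
|g-c_{\zeta^0}\nabla f|\lesssim\epsilon M
\end{equation}
on $\Gamma$. By the maximum principle, \eqref{eq:local} holds at all points of $\CC$ within $\rho/8$ of $\zeta^0$.

Let $\zeta^0,\zeta^1\in\CC_{3\kappa^2}$ be at most $\kappa^{-5}$ apart, and let $\zeta'$ be given by (R2) for $\zeta^0$. At $\zeta'$ the bound \eqref{eq:local} holds for both centres, and $|\nabla f|=|\tilde x||\nabla x|\gtrsim M$. Therefore $|c_{\zeta^0}-c_{\zeta^1}|\lesssim\epsilon$.

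By Lemma~\ref{lem:conn}, any two points of $\CC_{3\kappa^2}$ are joined by a chain of such steps. The set $\{|\re\zeta|\le3\kappa^2\}$ splits into $\lesssim1$ cells of diameter $\kappa^{-5}$, and a shortest chain visits each cell at most twice. So all the constants $c_{\zeta^0}$ agree up to $O_\kappa(\epsilon)$.
\end{proof}

The last lemma collects the three spectral gaps.

\begin{lemma}\label{lem:gaps}
\begin{itemize}
\item[(a)] $\|\RR_fg\|\gtrsim\dist(g,\mathbb K)$ for all $g\in\PP_Q^2$.
\item[(b)] $\|f\nabla z-z\tilde x\nabla x\|\gtrsim\dist(z,\C x)$ for all $z\in\PP_P$.
\item[(c)] $\mu\gtrsim1$.
\end{itemize}
\end{lemma}
\begin{proof}
In each part we write $\epsilon'=\epsilon+e^{-\kappa}$, show that $1\lesssim\epsilon'$, and apply \eqref{eq:absorb}.

(a) It suffices to take a unit vector $g\perp\mathbb K$. Put $\epsilon=\|\RR_fg\|$. Lemma~\ref{lem:res}, applied to $x$ and to $\tilde x$, gives constants $c_+$ and $c_-$. The vector
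\[
h=g-c_+\tilde x\nabla x-c_-x\nabla\tilde x
\]
has $\|h\|\lesssim1$, and $|h|\lesssim\epsilon m_Q$ on $\CC_{3\kappa^2}\cup\tilde\CC_{3\kappa^2}$. By Lemma~\ref{lem:div}, $h_i=xq_i+O_\kappa(\epsilon')$ with $q_i\in\PP_{-P}$ and $\|q_i\|\lesssim1$. Hence $|xq_i|\lesssim\epsilon'm_Q$ on $\tilde\CC_{3\kappa^2}$. Lemmas~\ref{lem:loop} and \ref{lem:div}, applied to $\tilde x$, give $q_i=b_i\tilde x+O_\kappa(\epsilon')$ with $b_i\in\C$. Thus $h=fb+O_\kappa(\epsilon')$, and $1=\dist(g,\mathbb K)\lesssim\epsilon'$.

(b) Take a unit vector $z\perp x$ and put $\epsilon=\|\tilde x(x\nabla z-z\nabla x)\|$. By Lemma~\ref{lem:chart}(c), $\|x\nabla z-z\nabla x\|\lesssim\epsilon$. On $\CC$ this gives $|z||\nabla x|\lesssim\epsilon m_P^2$, so $|z|\lesssim\epsilon m_P$ by (R1). Lemma~\ref{lem:div} yields $1=\dist(z,\C x)\lesssim\epsilon'$.

(c) Let $W=\bm x\bm h^*+\bm h\bm x^*$, with $\|h\|=1$ and $\bm x^*\bm h$ real. Then $\|W\|_F\le2$. Put $\epsilon=\|\A W\|=\|h\tilde x+x\tilde h\|$. On $\CC$ we have $|h\tilde x|\lesssim\epsilon m_Q$. By Lemmas~\ref{lem:loop} and \ref{lem:div}, $h=cx+O_\kappa(\epsilon')$. Since $\bm x^*\bm h$ is real and $\|x\|\gtrsim1$, we get $|\operatorname{Im}c|\lesssim\epsilon'$. Since $\A W=2(\re c)f+O_\kappa(\epsilon')$ and $\|f\|\ge\|x\|^2$, we get $|\re c|\lesssim\epsilon'$. Hence $1=\|h\|\lesssim\epsilon'$.
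\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}\label{sec:det}
By Lemma~\ref{lem:conn}, (R1) and (R2), there are $\zeta_+\in\CC$ and $\zeta_-\in\tilde\CC$ at which $|\nabla f|\gtrsim m_Q$. An element $g\in\mathbb K$, written as in \eqref{eq:kernel}, satisfies
\begin{equation}\label{eq:coef}
g(\zeta_\pm)=c_\pm\nabla f(\zeta_\pm),\qquad\text{and hence}\qquad|c_+|+|c_-|+|b|\lesssim\|g\|.
\end{equation}
In particular $\dim\mathbb K=4$.

\paragraph{The initialization.}
We compare each step on $y$ with the same step on $f$, taking $C_2$ large.

\emph{Step 1.} By \eqref{eq:vertex} and Lemma~\ref{lem:chart}(c), $|f_k|\ge\kappa^{-4}$ at the vertices of $Q$. So $Q$ is found exactly.

\emph{Step 2.} By \eqref{eq:coef}, the map $(c,b)\mapsto c\nabla f+fb$ has smallest singular value $\gtrsim1$. Thus $\|\mathscr Q_y-\mathscr Q_f\|\lesssim\eta$. Also $\|\RR_y-\RR_f\|\lesssim\eta$. By Lemma~\ref{lem:gaps}(a), the kernel of $\RR_f^*\RR_f+\mathscr Q_f$ is the line $\mathbb K\cap\mathbb K_f^\perp$, and the other eigenvalues are $\gtrsim1$. So the computed eigenvector is within $O_\kappa(\eta)$ of a unit vector
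\[
w=c_+\tilde x\nabla x+c_-x\nabla\tilde x+fb
\]
on this line. Here $|c_\pm|\lesssim1$. Also $|c_+-c_-|\gtrsim1$, because $1=\dist(w,\mathbb K_f)\le|c_+-c_-|\,\|\tilde x\nabla x\|$.

\emph{Step 3.} We have $w_i-c_+\partial_if\in x\PP_{-P}$ and $w_i-c_-\partial_if\in\tilde x\PP_P$. Their product lies in $f\PP_Q$. Hence the noiseless least squares problem has a solution of zero residual with $\alpha=c_++c_-$ and $\beta=c_+c_-$. Its matrix is
\[
(\alpha,\beta,u_1,u_2)\mapsto\big(-\alpha w_i\partial_if+\beta(\partial_if)^2-fu_i\big)_{i=1,2}.
\]
If an output has norm $\epsilon$, evaluation at $\zeta_\pm$ gives $|\beta-\alpha c_\pm|\lesssim\epsilon$. So $|\alpha|+|\beta|\lesssim\epsilon$, and then $\|u_i\|\lesssim\epsilon$ by two applications of Lemma~\ref{lem:chart}(c). The matrix therefore has smallest singular value $\gtrsim1$, and $\alpha,\beta$ are found to within $O_\kappa(\eta)$. The roots are separated, so they are found to the same accuracy. Exchanging them exchanges the roles of $x$ and $\tilde x$. We may thus assume that $g=\tilde x\nabla x+fb'+O_\kappa(\eta)$, with $|b'|\lesssim1$.

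\emph{Step 4.} Write $k^0=v^0-v^1$ with $v^0,v^1\in P$, and put $x'=e^{-v^0\cdot\zeta}x$. By \eqref{eq:vertex}, the new $g$ is $\tilde x'\nabla x'+O_\kappa(\eta)$. At a vertex $k=v-v'$ we have $g_k/y_k=v-v^0+O_\kappa(\eta)$. So rounding gives $P_0=P-v^0$ exactly.

\emph{Step 5.} Lemma~\ref{lem:gaps}(b) is invariant under a common translation of $x$ and $z$. It shows that $z$ is within $O_\kappa(\eta)$ of a unit multiple of $x'$. Since $|y_0-\|x\|^2|\le\eta$,
\begin{equation}\label{eq:init}
\|Z_0-\bm x'\bm x'^*\|_F\lesssim\eta .
\end{equation}

\paragraph{The iteration.}
Write $X=\bm x'\bm x'^*$, $\Pj=\Pj_X$, $E_l=Z_l-X$ and $d_l=\|E_l\|_F$. Suppose $d_l\le\|x\|^2/2$. Three estimates show that the iteration is linear up to second order.
\begin{itemize}
\item \emph{Tangent spaces.} From $(I-\Pi_{Z_l})X=-(I-\Pi_{Z_l})E_l$ we get $\|\Pi_{Z_l}-\Pi_X\|\le d_l/\|x\|^2$. Hence $\|\Pj_{Z_l}-\Pj\|\lesssim d_l$.
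\item \emph{Normal component.} We have $E_l-\Pj E_l=(I-\Pi_X)Z_l(I-\Pi_X)$. Its norm is at most $\|Z_l\|\,\|\Pi_{Z_l}-\Pi_X\|^2\lesssim d_l^2$.
\item \emph{Retraction.} If $Z_l=\bm z\bm z^*$ and $W=\bm z\bm h^*+\bm h\bm z^*$ with $\bm z^*\bm h$ real, then $Z_l+W=(\bm z+\bm h)(\bm z+\bm h)^*-\bm h\bm h^*$. So $\mathscr H_1$ moves $Z_l+W$ by at most $\|h\|^2\lesssim\|W\|_F^2$.
\end{itemize}
Let $E_*$ minimize $\|\A E-e\|$ over $E\in\mathbb S_X$. Then $\|E_*\|_F\le\eta/\mu$ and $\Pj\A^*e=\Pj\A^*\A E_*$. The three estimates give
\[
E_{l+1}-E_*=(\Pj-n^{-1}\Pj\A^*\A\Pj)(E_l-E_*)+O_\kappa\big((d_l+\eta)^2\big).
\]
The operator on the right has norm at most $1-\theta$, where $\theta=\mu^2/n\gtrsim1$ by Lemma~\ref{lem:gaps}(c). With $a_l=\|E_l-E_*\|_F$, this reads
\[
a_{l+1}\le(1-\theta)a_l+\kappa^{C_3}(a_l^2+\eta^2)
\]
for an absolute constant $C_3\ge5$. Take $C_2$ so large that $\eta/\mu\le\kappa^{-5}$ and, by \eqref{eq:init}, $a_0+2\kappa^{C_3}\eta^2/\theta\le\theta\kappa^{-C_3}/2$. Induction then gives
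\[
a_l\le(1-\theta/2)^la_0+2\kappa^{C_3}\eta^2/\theta ,
\]
and keeps $d_l\le\|x\|^2/2$. Since $a_0\le1$ and $d_l\le a_l+\eta/\mu$, this proves (b).

\paragraph{Global stability.}
The bound on $\mu$ in (a) is Lemma~\ref{lem:gaps}(c). Let $z\in\PP_P$ and $\epsilon=\|z\tilde z-f\|$. Since $\|z\|^2\le1+\epsilon$, we may assume that $\epsilon$ is below any fixed negative power of $\kappa$. The vector $g=\tilde z\nabla z$ lies in the kernel of $\RR_{z\tilde z}$. By Lemma~\ref{lem:gaps}(a),
\[
g=c_+\tilde x\nabla x+c_-x\nabla\tilde x+fb+O_\kappa(\epsilon),
\]
with coefficients bounded by \eqref{eq:coef}. Evaluating $g_i\big(\partial_i(z\tilde z)-g_i\big)=z\tilde z\,\partial_iz\,\partial_i\tilde z$ at $\zeta_+$ gives $|c_+(1-c_+)|\lesssim\epsilon$. Comparing coefficients at a vertex $v-v'$ of $Q$ gives
\begin{equation}\label{eq:cmp}
v=c_+v-c_-v'+b+O_\kappa(\epsilon).
\end{equation}
Subtracting the same relation at $v'-v$ shows that $c_++c_-=1+O_\kappa(\epsilon)$. So $(c_+,c_-)$ is within $O_\kappa(\epsilon)$ of $(1,0)$ or of $(0,1)$.

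In the first case \eqref{eq:cmp} gives $|b|\lesssim\epsilon$, so $g=\tilde x\nabla x+O_\kappa(\epsilon)$. Since $z\tilde z\nabla z=zg$, Lemma~\ref{lem:gaps}(b) gives $z=\lambda x+O_\kappa(\epsilon)$. The constant coefficient of $z\tilde z-f$ shows that $|\lambda|=1+O_\kappa(\epsilon)$, as required.

In the second case \eqref{eq:cmp} shows that all sums $v+v'$ equal one lattice point $b_0=b+O_\kappa(\epsilon)$. Thus $P=b_0-P$. The associate $z'=e^{b_0\cdot\zeta}\tilde z$ lies in $\PP_P$, and $\tilde z'\nabla z'=b_0z\tilde z+\nabla(z\tilde z)-g=\tilde x\nabla x+O_\kappa(\epsilon)$. The first case applies to $z'$. \qed

\subsection{Proof of Theorem~\ref{thm:prob}}\label{sec:prob}
The vertex coefficients are almost surely nonzero. All events below include the condition $\|x\|\le1$.

\paragraph{Failure of (R1).}
Suppose (R1) fails at $\zeta$, and let the vertex $v$ attain $m_P(\zeta)$. Write $e^{-v\cdot\zeta}x=x_v+q$, where $q$ does not involve $x_v$. Then $|x_v+q(\zeta)|\le1/\kappa$ and $|\nabla q(\zeta)|\le3N/\kappa$.

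Let $\ell_1,\ell_2$ be the edge vectors of $P$ leaving $v$, and put $\Delta=|\det(\ell_1,\ell_2)|$. By Cramer's rule, each lattice point $k\in P$ satisfies $k-v=(a_1\ell_1+a_2\ell_2)/\Delta$ with integers $0\le a_i\le2N^2$. Choose a representative of $\zeta$ in $\C^2$ and put $s_i=e^{\ell_i\cdot\zeta/\Delta}$. Then $|s_i|\le1$, and $q(\zeta)=q_v(s_1,s_2)$ for a polynomial $q_v$ of degree at most $4N^2$. Its derivatives up to order two are bounded by $N^C$ on the unit bidisc. Moreover
\[
|s_i\partial_iq_v(s)|=|\det(\nabla q(\zeta),\ell_{3-i})|\le N^C/\kappa .
\]
Let $I=\{i:|s_i|\ge\kappa^{-1/2}\}$, and obtain $s'$ from $s$ by setting the other coordinates to zero. With $\epsilon=N^C\kappa^{-1/2}$, the restriction $q_{v,I}$ of $q_v$ to $\C^I$ satisfies
\[
|x_v+q_{v,I}(s')|\le\epsilon,\qquad|\nabla q_{v,I}(s')|\le\epsilon .
\]
Apply Fact~\ref{f:yom} to $|\nabla q_{v,I}|^2/\epsilon^2$ on the ball of radius $\sqrt2$ in $\C^I$. On each piece, $q_{v,I}$ varies by at most $N^C\epsilon$. So $x_v$ lies in one of $N^C$ discs of radius $N^C\epsilon$, and these discs depend only on the other coefficients. (If $I$ is empty, there is a single disc.) By \eqref{eq:spread} and a union bound over $v$ and $I$, (R1) fails with probability at most $N^C/(\sigma\sqrt\kappa)$.

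\paragraph{Failure of (R2).}
Put $r=\kappa^{-5}$. Take an $r/10$-net of $\{|\re\zeta|\le3\kappa^2\}$ with at most $\kappa^{25}$ points. For a net point $w$, let $\mathcal B_w$ be the set of $x\in\PP_P$ such that
\begin{itemize}
\item $\|x\|\le1$ and (R1) holds;
\item $\CC$ has a point within $r/10$ of $w$;
\item $|\tilde x|<\kappa^{-B}m_{-P}$ at all points of $\CC$ within $r/2$ of $w$.
\end{itemize}
If (R1) holds and (R2) fails, then $x$ lies in some $\mathcal B_w$. For a large absolute constant $A$, put
\[
\tau_2=\kappa^{-A},\qquad\tau_1=\kappa^{-2A-30},\qquad B=3A+30 .
\]
The implicit exponents below come only from (R1), so they do not depend on $A$.

\emph{Claim: each $x\in\mathcal B_w$ has a vertex $v$ such that $x+\tau e^{v\cdot\zeta}\notin\mathcal B_w$ whenever $\tau_1\le|\tau|\le\tau_2$.}

Suppose instead that for every vertex $v$ there is $\tau_v$ in this range with $x+\tau_ve^{v\cdot\zeta}\in\mathcal B_w$. Let $\zeta\in\CC$ be within $r/4$ of $w$. Choose a unit vector $\nu\in\C^2$ with $|\partial_\nu x(\zeta)|\ge m_P(\zeta)/\kappa$. By Taylor's formula and Rouch\'e's theorem, the perturbed polynomial has a zero $\zeta+s\nu$ with
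\[
s=-\tau_ve^{v\cdot\zeta}/\partial_\nu x(\zeta)+O_\kappa(|\tau_v|^2).
\]
For large $A$ this zero is within $r/2$ of $w$. The perturbed twin takes there the value
\[
\tilde x(\zeta)+s\,\partial_\nu\tilde x(\zeta)+\overline{\tau_v}\,e^{-v\cdot\zeta}+O_\kappa\big(|\tau_v|^2m_{-P}(\zeta)\big).
\]
Both this value and $\tilde x(\zeta)$ have modulus at most $C\kappa^{-B}m_{-P}(\zeta)$. Put $G=\partial_\nu\tilde x(\zeta)/\partial_\nu x(\zeta)$, which does not depend on $v$. Put $\omega_v=\overline{\tau_v}/\tau_v$, which does not depend on $\zeta$. Dividing by $\tau_v$ gives
\begin{equation}\label{eq:G}
|Ge^{v\cdot\zeta}-\omega_ve^{-v\cdot\zeta}|\le\gamma\,m_{-P}(\zeta),\qquad\gamma=\kappa^C(\tau_2+\kappa^{-B}/\tau_1)=2\kappa^{C-A}.
\end{equation}

Let the vertices $v_+$ and $v_-$ maximize and minimize $v\cdot\re\zeta$, so that $m_{-P}(\zeta)=|e^{-v_-\cdot\zeta}|$. By \eqref{eq:G}, $|Ge^{v_-\cdot\zeta}|\ge m_{-P}/2$ and $|Ge^{v_+\cdot\zeta}|\le2m_{-P}$. Hence $|e^{(v_+-v_-)\cdot\zeta}|\le4$, and $m_{-P}\le4|e^{-v\cdot\zeta}|$ for every $v$. Now \eqref{eq:G} gives $|Ge^{2v\cdot\zeta}-\omega_v|\le4\gamma$. So, for all vertices $v,v'$,
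\[
|e^{2(v-v')\cdot\zeta}-\omega_v/\omega_{v'}|\le C\gamma .
\]
By Lemma~\ref{lem:chart}(a), there are two points $\zeta^0,\zeta^1\in\CC$ within $r/4$ of $w$ that are at least $r/10$ apart. Apply the last bound at both. Since $|2(v-v')\cdot(\zeta^0-\zeta^1)|<1$, we obtain $|(v-v')\cdot(\zeta^0-\zeta^1)|\le C\gamma$. The polygon has three non-collinear vertices, so Cramer's rule gives $|\zeta^0-\zeta^1|\le CN\gamma$. This is less than $r/10$ when $A$ is large, a contradiction. The claim is proved.

Let $\mathcal B_{w,v}$ be the set of $x\in\mathcal B_w$ for which $v$ is as in the claim. Fix all coefficients except $x_v$. The values of $x_v$ that put $x$ in $\mathcal B_{w,v}$ lie in the unit disc, and no two of them are at a distance in $[\tau_1,\tau_2]$. Splitting the disc into cells of diameter $\tau_2$ shows that they are covered by $C\tau_2^{-2}$ discs of radius $\tau_1$. By \eqref{eq:spread},
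\[
\Pr(x\in\mathcal B_{w,v})\le C\tau_1\tau_2^{-2}/\sigma=C\kappa^{-30}/\sigma .
\]
There are at most $\kappa^{27}$ pairs $(w,v)$. So the probability that (R1) holds and (R2) fails is at most $C\kappa^{-3}/\sigma$. \qed

\section{Conclusion and Future Direction}
In two or more dimensions, one oversampled Fourier pattern suffices for polynomial-time and polynomially stable recovery, once the extreme pixels of the image are slightly random. Riemannian gradient descent then attains the best possible error to first order in the noise.

The guarantee is a complexity statement. It requires inverse polynomial noise, and we report no numerical experiments. It would be valuable to determine the true noise threshold for random images, and to treat missing low frequencies. The key lemmas make little use of the relation between $x$ and $\tilde x$, so multidimensional blind deconvolution is another natural problem to study by this method.

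\end{document}
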